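\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fL}{\mathfrak L}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\wL}{\widetilde L}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Cohomology of moduli spaces of rank two bundles on surfaces}
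\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

\subsection{}
Moduli spaces of bundles fail to be compact because a bundle can degenerate at finitely many points. By recording these points with multiplicities, one obtains Drinfeld's compactification in the case of parabolic bundles on a curve, and Uhlenbeck's compactification in the case of vector bundles on a surface. The intersection cohomology sheaf of the former was found in \cite{BFGM}, and that of the latter in \cite{Ba} and \cite{BFG}.

On a surface, the object of original interest is the open moduli space itself. By \cite{Do} it is the moduli space of anti-self-dual connections, whose homology has been studied since \cite{AJ}. The main result of this paper is a formula for its rational cohomology in rank two, valid in all degrees and for all values of the second Chern class.

\subsection{The spaces $N_k$}
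Let $S$ be a smooth connected complex projective surface, $H$ an ample divisor, and $D$ a line bundle with $D\cdot H$ odd. In this Introduction we assume that
\begin{equation}\tag{$*$}
K_S\simeq\cO_S\quad\text{or}\quad K_S\cdot H<0.
\end{equation}
This includes K3, abelian and del Pezzo surfaces. The moduli space $N_k$ of stable rank two bundles with determinant $D$ and $c_2=k$ is then smooth of dimension
$$d_k=4k-D^2-3\chi(\cO_S).$$
It is open in the Gieseker space $M_k$ and in the Uhlenbeck space $U_k$.

The Betti numbers of $M_k$ are known in many cases, and they determine the virtual Poincar\'e polynomial of $N_k$, cf.\ \cite{Y1}, \cite{Go}. They do not give the Betti numbers of $N_k$, since its cohomology is not pure. The general results on these numbers that we know of concern low degrees or the limit of large $k$: see \cite{Tau}, \cite{Li}, and \cite{BHMM} for the four-sphere.

\subsection{Vector fields on the line}
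Let $\fl$ be the Lie algebra of polynomial vector fields on the line vanishing to second order at the origin, and put $\fl_S=\fl\otimes H^*(S)$. We construct an action of $\fl_S$ on $V=\bigoplus_k IH^*(U_k)$ and prove (Theorem \ref{main}) that
$$\bigoplus_k H_c^*(N_k)\simeq H^*(\fl_S,V).$$
The Lie algebra cohomology degree measures the failure of purity.

Actions of this kind are known: see \cite{SV}, \cite{MO}, \cite{BFN} for the plane, and \cite{Ne2}, \cite{MMSV} for Gieseker spaces of projective surfaces. What is new here is that the action determines the cohomology of the open stratum. The statement has the same shape as Knudsen's formula for the homology of configuration spaces \cite{Kn}.

\subsection{K3 surfaces}
For a K3 surface the module $V$ is a space of polynomials, on which $\fl_S$ acts by explicit differential operators of second order (Theorem \ref{K3}). Thus no geometry is left in the answer. For instance, if $d_k=6$, the Poincar\'e polynomial of $N_k$ is
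$$1+22t^2+254t^4+2024t^6+231t^7+22t^9.$$

The formula has an unexpected consequence (Theorem \ref{vanishing}). Put $d=d_k$, so that $N_k$ is a manifold of real dimension $2d$. Then
$$H^i(N_k,\Q)=0\quad\text{for}\quad i>d+4\sqrt d,$$
and this becomes false if $4$ is replaced by $3.8$. So $N_k$ has asymptotically the rational homological dimension of an affine variety, although it carries no non-constant regular function. One may compare this with Harer's theorem on the moduli space of curves \cite{Ha}.

\subsection{Relation with Drinfeld's compactifications}
Braverman and Gaitsgory \cite{BG} resolved the extension by zero of the constant sheaf from $\operatorname{Bun}_B$ to Drinfeld's compactification. Their resolution is a Chevalley complex of perverse sheaves, for the nilpotent radical of the dual Borel subalgebra. We construct such a resolution on $U_k$, with $\fl$ in place of that Lie algebra (Theorem \ref{resolution}).

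The terms of our complex are not perverse, so a priori it has no total object. The key observation is that they lie in the heart of another t-structure, in which every point of degeneration is counted twice. Exactness is then proved by the method of \cite{BFGM}: one passes to local models, contracts them onto a symmetric power of a curve, and uses purity. The commutation relations are local, so it suffices to find them on one surface. We do this on a K3 surface, where Markman's theorem \cite{Ma} reduces the question to Lehn's theorem \cite{Le} on Hilbert schemes.

Without $(*)$ we still obtain the resolution and a spectral sequence, for the locus of unobstructed bundles, but we do not prove degeneration. We do not treat ranks greater than two, where the t-structure argument fails.

\subsection{Notation}
Cohomology has rational coefficients, and all functors on sheaves are derived. Intersection cohomology sheaves are normalized to be perverse. We write $\omega_X$ for the dualizing complex, so $\omega_{S^p}=\Q[4p]$. Weights are those of mixed Hodge modules \cite{Sa}; Tate twists are omitted until Sect.~\ref{weights}. For a partition $\lambda$, we denote by $|\lambda|$ its size and by $\ell(\lambda)$ the number of its parts.

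\section{Uhlenbeck compactifications}

\subsection{}
Let $S$, $H$, $D$ be as above, but do not assume $(*)$. Let $\mathfrak U_k$ be the stack of complexes $\cE$ on $S$ with $c_2=k$ and an isomorphism $\det\cE\simeq D$, such that $\mathcal H^0(\cE)$ is a stable torsion-free sheaf of rank two, $\mathcal H^1(\cE)$ has finite length, and the other cohomology sheaves vanish. We divide all automorphism groups by $\pm1$.

According to \cite{Ta}, this stack has a projective good moduli space. Its points correspond to the complexes
$$E\oplus\bigoplus_i\cO_{x_i}^{\oplus n_i}[-1],$$
where $E$ is a stable bundle. We write such a point as $(E,\sum n_ix_i)$, and denote the reduced moduli space by $U_k$. The open substack where $\mathcal H^1=0$ is the Gieseker space $M_k$. It comes with a projective morphism $\pi:M_k\to U_k$. Direct sum defines finite morphisms $U_{k-n}\times S^{(n)}\to U_k$.

Call $E$ obstructed if $H^2(S,\End_0E)\neq0$. The sheaves $F$ admitting a non-zero traceless map $F\to F\otimes K_S$ form a closed subset of each Gieseker space, and their double duals are obstructed. Hence the points $(E,\sum n_ix_i)$ with $E$ obstructed form a closed subset of $U_k$. \emph{From now on we remove it from $U_k$, and remove its preimages from $M_k$ and $N_k$.} Under $(*)$ nothing is removed.

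\subsection{}
The space $U_k$ is the disjoint union of the locally closed subsets $\Sigma_n=N_{k-n}\times S^{(n)}$. For a partition $\lambda$ of $n$, let $Y_\lambda\subset\Sigma_n$ be the stratum where the multiplicities of the cycle are the parts of $\lambda$. Let $j:N_k\to U_k$ be the open embedding, and put $I_k=\IC_{U_k}$.

For a sequence $\bn=(n_1,\dots,n_p)$ of positive integers with sum $|\bn|$, consider the map
$$a_\bn:U_{k-|\bn|}\times S^p\to U_k,\qquad (u,x_1,\dots,x_p)\mapsto u+\textstyle\sum n_ix_i,$$
and put
$$I_\bn=a_{\bn*}(I_{k-|\bn|}\boxtimes\omega_{S^p}).$$
For the empty sequence this is $I_k$. If $|\bn|=n$, the trace map of the diagonal $S\to S^p$ gives a morphism $\Delta_*:I_{(n)}\to I_\bn$.

\subsection{}
The graded Lie algebra $\fl_S$ is spanned by elements $L_n(\alpha)$, for $n\geq1$ and $\alpha\in H^*(S)$, with
$$[L_m(\alpha),L_n(\beta)]=(m-n)L_{m+n}(\alpha\beta).$$
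Put $V_k^q=H_c^q(U_k,I_k)$ and $V=\bigoplus_{k,q} V_k^q$. We call $k$ the charge and $q$ the degree.

Suppose that $\fl_S$ acts on $V$, with $L_n(\alpha)$ mapping $V_k^q$ to $V_{k-n}^{q+\deg\alpha}$. The Chevalley complex has terms
$$V\otimes\Lambda^p\Big(\bigoplus_{n\geq1}H_*(S)\,\xi_n\Big).$$
Here $H_i(S)\xi_n$ has charge $n$ and degree $-i$, and exterior powers are taken with the sign rule. The differential preserves charge and degree. We denote the components of its cohomology by $H^p(\fl_S,V)_k^q$.

\begin{thm}\label{main}
The space $V$ carries a canonical action of $\fl_S$ as above, with the following properties.
\begin{enumerate}
\item For every $k$ there is a spectral sequence
$$E_2^{p,q}=H^p(\fl_S,V)_k^q\ \Longrightarrow\ H_c^{d_k+p+q}(N_k).$$
\item Under $(*)$ it degenerates, and
$$\gr^W_{d_k+q}H_c^{d_k+p+q}(N_k)\simeq H^p(\fl_S,V)_k^q.$$
\end{enumerate}
\end{thm}

\subsection{}\label{Fock}
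Now let $S$ be a K3 surface. Consider the polynomial ring
$$F=\Sym\Big(\bigoplus_{i>0\text{ odd}}H^*(S)\,t_i\Big).$$
We give $\alpha t_i$ level $i$ and degree $\deg\alpha-2$, and denote by $F_e$ the component of level $e$. For odd $i>0$, let $b_{-i}(\alpha)$ be multiplication by $\alpha t_i$, and let $b_i(\alpha)$ be the derivation sending $\beta t_j$ to $i\,\delta_{ij}\int_S\alpha\beta$. The usual quadratic expressions
$$\mathsf L_n(\alpha)=\frac14\sum_{\substack{i+j=2n\\ i,j\in\mathbb Z\text{ odd}}}(b_i\otimes b_j)(\Delta_*\alpha)$$
define an action of $\fl_S$ on $F$. Here $(b_i\otimes b_j)(\alpha'\otimes\alpha'')=b_i(\alpha')b_j(\alpha'')$. The operator $\mathsf L_n(\alpha)$ lowers the level by $2n$.

\begin{thm}\label{K3}
For a K3 surface there are graded isomorphisms $V_k\simeq F_{d_k/2}$ which carry $L_n(\alpha)$ to $\mathsf L_n(\alpha)$. Thus $H_c^*(N_k)[d_k]$ is the cohomology of the level $d_k/2$ part of the Chevalley complex of $F$, where $\xi_n$ has level $2n$.
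\end{thm}

\begin{thm}\label{vanishing}
Let $S$ be a K3 surface and $d=d_k\geq0$.
\begin{enumerate}
\item $H^i(N_k)=0$ for $i>d+\frac12\sqrt{61d}$.
\item If $d=50s^2+48s$ for an integer $s\geq1$, then $H^{d+27s}(N_k)\neq0$.
\end{enumerate}
\end{thm}

Note that $\frac12\sqrt{61}<4$ and $27/\sqrt{50}>3.8$. For fixed $S$ and $D$, all $s$ of one parity occur in (2).

\section{Local models}

\subsection{}
Let $U_n^\fr=\mu^{-1}(0)/\!/GL_n$ be the reduced ADHM space of framed ideal instantons of rank two, where $\mu(B_1,B_2,i,j)=[B_1,B_2]+ij$. Let $M_n^\fr\to U_n^\fr$ be its resolution by framed sheaves. The constructions of Sect.~1.2 apply to these spaces, with $S=\C^2$ and $d_n=4n$.

The variety $U_n^\fr$ is normal \cite{CB}, and $U_1^\fr=\C^2\times\C^2/{\pm1}$. The fiber of the resolution over the origin is the punctual Quot scheme $Q_n$. It is irreducible of dimension $2n-1$ (\cite{Ba}, \cite{EL}). It has the same cohomology as $M_n^\fr$, and by \cite[Sect.~3]{NY}
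\begin{equation}\label{quot}
\sum_{n,i}\dim H^i(Q_n)\,t^{i-4n}z^n=\prod_{m\geq1}\frac1{(1-t^{-2}z^m)(1-t^{-4}z^m)}.
\end{equation}
In particular, $H^2(Q_n)$ is one-dimensional for $n\geq1$.

The next proposition says that the spaces $U_n^\fr$ play the role of the Zastava spaces of \cite{BFGM}.

\begin{prop}\label{local}
Let $u=(E,\sum n_ix_i)$ be a point of $U_k$ or of $U_k^\fr$, where the $x_i$ are distinct, and let $n=\sum n_i$. An analytic neighborhood of $u$ is isomorphic to a neighborhood of the origin in
$$\C^{d_{k-n}}\times\prod_iU_{n_i}^\fr.$$
The isomorphism preserves the partition attached to a point, and lifts to the Gieseker spaces.
\end{prop}

\begin{proof}
Let $\cE$ be the complex corresponding to $u$. Its automorphism group is $G=\prod GL_{n_i}$. Its deformations with fixed determinant are governed by the derived global sections of its complex of traceless endomorphisms. This complex is the direct sum of $\End_0E$ and of complexes supported at the $x_i$.

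Restrict deformations of $\cE$ to the completed local rings at the $x_i$. On tangent spaces this map is surjective, with kernel $H^1(S,\End_0E)$. On obstruction spaces it is bijective, because $E$ is unobstructed. So the map is formally smooth. Since $G$ is reductive, the $G$-equivariant miniversal deformation space of $\cE$ is therefore a product. One factor is the formal completion of $H^1(S,\End_0E)$, with trivial action. The others are the miniversal spaces of the complexes $\cO^{\oplus2}\oplus\C^{n_i}[-1]$ over $\C[[x,y]]$.

The stack $[\mu^{-1}(0)/GL_{n}]$ classifies complexes of the same kind on $\PP^2$, framed along a line \cite[Sect.~5]{BFG}. The argument applies to it with $\End_0E$ replaced by $\End E(-1)$, which is acyclic when $E$ is trivial. Thus the completion of $\mathfrak U_k$ at $\cE$ is isomorphic to the completion at the origin of
$$\C^{d_{k-n}}\times\prod_i[\mu^{-1}(0)/GL_{n_i}].$$
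The same holds in the framed case.

By \cite{AHR}, two such stacks with isomorphic completions at closed points have a common \'etale neighborhood $[\operatorname{Spec}A/G]$. By Luna's fundamental lemma it may be chosen to be pulled back from \'etale neighborhoods in the two good moduli spaces. This gives the required isomorphism.

The partition is preserved, since it is determined by the stabilizer. The condition $\mathcal H^1=0$ is local on the surface, so the formal isomorphism preserves it. On the ADHM side it is semistability for a character of $G$. It therefore has the same description near $u$, and every equivariant isomorphism preserves it.
\end{proof}

\subsection{}\label{intrinsic}
We say that a complex space $X$ is \emph{of Uhlenbeck type} if it is locally isomorphic to products $\C^a\times\prod U_{n_i}^\fr$. The isomorphisms of Proposition \ref{local} are not canonical, so we need to know that the following structures depend only on $X$.

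First, the resolution $\pi:\widetilde X\to X$ is canonical. Let $\partial$ be its exceptional divisor, the closure of $\pi^{-1}(Y_{(1)})$. On $M_n^\fr$ it has degree $-2$ on a contracted line, and $H^2(M_n^\fr)$ is one-dimensional. So $-\partial$ is relatively ample, and
$$\widetilde X=\operatorname{Proj}\bigoplus_m\pi_*\cO(-m\partial).$$
The ideal $\pi_*\cO(-m\partial)$ is the $m$-th symbolic power of the ideal of the singular locus, since $X$ is normal and has an $A_1$-singularity along $Y_{(1)}$.

Next, $Y_{(n)}$ is the locus where the fiber of $\pi$ has dimension $2n-1$ and second Betti number one. Let $X_{(n)}$ be the normalization of its closure. For $X=U_k$ this is $U_{k-n}\times S$. It is again of Uhlenbeck type, and by iterating we obtain spaces $X_\bn$, equal to $U_{k-|\bn|}\times S^p$ for $X=U_k$.

Finally, the transposition $X_{(m,n)}\simeq X_{(n,m)}$ and the diagonal $X_{(m+n)}\to X_{(m,n)}$ are intrinsic. Indeed, they are the only maps over $X$, except that for $m=n$ the transposition is the deck involution.

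\subsection{}\label{stalks}
Put $P_k=\pi_*\Q[d_k]$. The map $\pi$ is semismall, every stratum is relevant, and the fibers are irreducible. As in \cite{Ba}, the decomposition theorem gives
\begin{equation}\label{decomp}
P_k=\bigoplus_\lambda\IC(\overline Y_\lambda)
=I_k\oplus\bigoplus_{n\geq1}I_{(n)}[-2]\oplus\bigoplus_{\ell(\lambda)\geq2}\IC(\overline Y_\lambda).
\end{equation}
Here $\IC(\overline Y_\lambda)$ is the summand of $I_\lambda[-2\ell(\lambda)]$ invariant under permutations of equal parts. Let $\iota:I_k\to P_k$ be the inclusion. Let $\rho_n:P_k\to I_{(n)}[-2]$ be the projection, normalized so that over $Y_{(n)}$ it is integration over $Q_n$.

Let $W_n$ be the cohomology of the stalk of $\IC_{U_n^\fr}$ at the origin. From \eqref{quot} and \eqref{decomp} we get
\begin{equation}\label{W}
\sum_{n,i}\dim W_n^i\,t^iz^n=\prod_{m\geq1}\frac1{1-t^{-4}z^m},
\end{equation}
which is the case $SL_2$ of the computation in \cite{BFG}. Thus $W_n$ has a basis indexed by the partitions $\nu$ of $n$, placed in degrees $-4\ell(\nu)$. In particular, $W_n^{-4}$ is a line. The stalk of $I_k$ at $(E,\sum n_ix_i)$ is $\big(\bigotimes_iW_{n_i}\big)[d_{k-n}]$.

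\section{The operators $L_n$}

\subsection{}
Consider complexes on $U_k$ constructible with respect to the strata $i_\mu:Y_\mu\to U_k$. By Proposition \ref{local}, the stratification is locally trivial along each stratum. Put
$$\bp(\mu)=-d_{k-|\mu|}-4\ell(\mu).$$
The middle perversity would have $2$ in place of $4$. By \cite[1.4.10]{BBD} there is a t-structure such that $A\in D^{\leq0}$ if every $i_\mu^*A$ lies in degrees $\leq\bp(\mu)$, and $A\in D^{\geq0}$ if every $i_\mu^!A$ lies in degrees $\geq\bp(\mu)$. Let $\mathcal A_k$ be its heart.

The two lemmas below also hold, with the same proofs, over open subsets of $U_k$ and on the local models.

\begin{lem}\label{heart}
Every $I_\bn$ belongs to $\mathcal A_k$. If $|\mu|>|\bn|$, then $i_\mu^!I_\bn$ lies in degrees $\geq\bp(\mu)+4$.
\end{lem}

\begin{proof}
Let $\bn$ have length $p$, and put $d'=d_{k-|\mu|}$. By Sect.~\ref{stalks}, the stalk of $I_\bn$ at $(E,\sum\mu_ix_i)$ has a basis indexed by the following data: an assignment of each entry of $\bn$ to one of the $x_i$, and a partition of the remaining multiplicity at each $x_i$.

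Let $r$ be $p$ plus the total number of parts of these partitions. The corresponding basis vector has degree $-d'-4r$. We have $r\geq\ell(\mu)$, so $I_\bn\in D^{\leq0}$. Also $r\geq p$, with strict inequality if $|\mu|>|\bn|$.

The Verdier dual of $I_\bn$ is $I_\bn[-4p]$, and $\dim Y_\mu=d'+2\ell(\mu)$. Hence the degrees occurring in $i_\mu^!I_\bn$ are
$$-2\dim Y_\mu+d'+4r-4p=\bp(\mu)+4(r-p).\qedhere$$
\end{proof}

\begin{lem}\label{support}
Let $A\in D^{\leq0}$ and $|\bn|=n>0$.
\begin{enumerate}
\item Restriction to $\Sigma_n$ is bijective on $\Hom(A,I_\bn)$. In particular, a morphism $A\to I_{(n)}$ is the same as a map of local systems $\mathcal H^{\bp((n))}(A)|_{Y_{(n)}}\to\Q$.
\item Suppose that $\phi:A\to I_\bn$ vanishes near each point of $\Sigma_n-Y_{(n)}$. Then $\phi=\Delta_*\circ\phi'$ for a unique $\phi':A\to I_{(n)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i$ be the closed embedding of $\bigcup_{m>n}\Sigma_m$. By Lemma \ref{heart}, $R\Hom(i^*A,i^!I_\bn)$ lies in degrees $\geq4$. So we may remove this closed subset. On its complement, $I_\bn$ is supported on the closed subset $\Sigma_n$, and $I_{(n)}$ on $Y_{(n)}$. This proves (1).

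For (2) we may now work on $\Sigma_n$. Let $h$ be the embedding of $\Sigma_n-Y_{(n)}$. The preimage of $Y_{(n)}$ in $N_{k-n}\times S^p$ is the diagonal, so there is a triangle
$$I_{(n)}\xrightarrow{\Delta_*}I_\bn\to h_*h^*I_\bn.$$
On $\Sigma_n-Y_{(n)}$ the complex $R\mathcal Hom(A,I_\bn)$ has no cohomology sheaves in negative degrees. Hence $\Hom^{-1}(h^*A,h^*I_\bn)=0$, and $h^*\phi$ vanishes because it vanishes locally. The assertion follows from the triangle.
\end{proof}

\subsection{}\label{defL}
Multiplication by the class of the exceptional divisor is a morphism $[\partial]:P_k\to P_k[2]$. Following Lehn's use of the boundary divisor in \cite{Le}, we put
$$\wL_n=\rho_n\circ[\partial]\circ\iota:\ I_k\to I_{(n)}.$$
Under Lemma \ref{support}(1) it corresponds to the functional
\begin{equation}\label{functional}
W_n^{-4}\subset H^{4n-4}(Q_n)\to\Q,\qquad w\mapsto\int_{Q_n}w\cup[\partial].
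\end{equation}
These morphisms can be composed, each acting on the factor $I_{k'}$ left by the previous one. We write
$$[\wL_m,\wL_n]=\wL_m\wL_n-\sigma\,\wL_n\wL_m:\ I_k\to I_{(m,n)},$$
where $\sigma$ transposes the two copies of $S$.

By Sect.~\ref{intrinsic}, all this makes sense on any space of Uhlenbeck type and is preserved by local isomorphisms. On a product the exceptional divisors add, and $\rho_n\iota=0$ on each factor. Therefore we have the \emph{factorization property}
\begin{equation}\label{product}
\wL_n=(\wL_n\boxtimes1)\oplus(1\boxtimes\wL_n)\quad\text{on }X'\times X''.
\end{equation}

\begin{thm}\label{relations}
\ \begin{enumerate}
\item The functional \eqref{functional} is non-zero for every $n\geq1$.
\item There are non-zero rational numbers $r_n$, independent of $S,H,D$ and $k$, such that the morphisms $L_n=r_n^{-1}\wL_n$ satisfy
$$[L_m,L_n]=(m-n)\,\Delta_*\circ L_{m+n}.$$
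\end{enumerate}
\end{thm}

The proof will be completed in Sect.~5, which does not use Sect.~4. Its local part is the following.

\begin{lem}\label{universal}
Assume Theorem \ref{relations}(1). Then there are constants $c_{mn}$, independent of $S,H,D$ and $k$, such that $[\wL_m,\wL_n]=c_{mn}\,\Delta_*\circ\wL_{m+n}$.
\end{lem}

\begin{proof}
The support of $I_{(m,n)}$ meets $\Sigma_{m+n}$ in $Y_{(m,n)}\cup Y_{(m+n)}$. Near a point of $Y_{(m,n)}$ the commutator vanishes, by Proposition \ref{local} and \eqref{product}. By Lemma \ref{support}, it equals $\Delta_*\circ\phi'$ for a unique $\phi'$.

The morphism $\phi'$ is given by a functional on the line $W_{m+n}^{-4}$, so it is a locally constant multiple of $\wL_{m+n}$. By uniqueness, the multiple can be computed near any point of $Y_{(m+n)}$. It is therefore the same as for $U_{m+n}^\fr$.
\end{proof}

\section{Resolution of the extension by zero}

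\subsection{}
We first find how the $L_n$ act on stalks. For a partition $\nu$ of $n$, let $L_\nu$ be the composition of the $L_{\nu_i}$. On the stalk at the origin of $U_n^\fr$ it gives a functional on $W_n^{-4\ell(\nu)}$.

\begin{prop}\label{cofree}
The functionals $L_\nu$ with $|\nu|=n$ form a basis of $W_n^*$.
\end{prop}

\begin{proof}
We use the contraction argument of \cite[Sect.~5]{BFGM}. The action
$$t\cdot(B_1,B_2,i,j)=(B_1,tB_2,i,tj)$$
contracts $U_n^\fr$ onto the symmetric power $\C^{(n)}$ of a coordinate line. Let $R$ be the $*$-restriction of $\IC_{U_n^\fr}$ to $\C^{(n)}$. It is also the $*$-direct image under the retraction. The first operation does not raise weights and the second does not lower them. So $R$ is pure, and hence a sum of shifted simple perverse sheaves.

If $\nu$ has $m_a$ parts equal to $a$, let $\cS_\nu$ be the direct image of the constant sheaf under
$$\prod_a\C^{(m_a)}\to\C^{(n)}.$$
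This map is finite and birational onto the closure of the stratum $\nu$, so $\cS_\nu[\ell(\nu)]$ is a simple perverse sheaf. Restricting $L_\nu$ and symmetrizing, we obtain a morphism
$$f_\nu:R\to\cS_\nu[4\ell(\nu)].$$
By \eqref{product} and Theorem \ref{relations}(1), it is non-zero on the stalks along the stratum $\nu$.

We claim that $R\simeq\bigoplus_\nu\cS_\nu[4\ell(\nu)]$. By \eqref{W}, the stalks of the two sides have the same graded dimensions everywhere. Suppose that the summands with support of dimension $>p$ are as claimed, and let $\ell(\nu)=p$. Along the stratum $\nu$ those summands account for the whole stalk, except for a line in degree $-4p$. So this stratum contributes exactly one summand, with a local system of rank one. The map $f_\nu$ trivializes that local system. The claim follows by descending induction on $p$.

Consequently, the $f_\nu$ with $\ell(\nu)=p$ define an endomorphism of the sheaf
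$$\mathcal H^{-4p}(R)=\bigoplus_{\ell(\nu)=p}\cS_\nu.$$
Up to a shift, this sheaf is a sum of pairwise non-isomorphic simple perverse sheaves, and the diagonal entries of the endomorphism are non-zero. So it is an isomorphism. Taking stalks at the origin proves the proposition.
\end{proof}

\subsection{}
Direct image under addition of cycles defines a symmetric monoidal product $\star$ on collections of complexes on the spaces $S^{(n)}$. In the same way these collections act on collections of complexes on the spaces $U_k$.

Let $\mathcal L$ be the collection whose $n$-th member, for $n\geq1$, is the direct image of $\omega_S$ under $x\mapsto nx$. The maps $(m-n)\Delta_*$ make it a Lie coalgebra. Theorem \ref{relations}(2) says that $I=(I_k)$ is a comodule over it. So we have the Chevalley complex
$$K^p=(I\star\Lambda^p\mathcal L)_k=\Big(\bigoplus_{\bn\in\mathbb Z_{>0}^p}I_\bn\Big)^{\mathrm{sign}},\qquad \delta:K^p\to K^{p+1}.$$
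It is finite by Bogomolov's inequality, and it lies in $\mathcal A_k$ by Lemma \ref{heart}.

\begin{thm}\label{resolution}
The complex $j_!\Q[d_k]$ belongs to $\mathcal A_k$, and the sequence
$$0\to j_!\Q[d_k]\to K^0\to K^1\to K^2\to\cdots$$
is exact in $\mathcal A_k$.
\end{thm}

\begin{proof}
We first show that the sequence is exact on the cohomology of every stalk. Fix a bundle $E$ and distinct points $x_1,\dots,x_s$. Let $\mathbb W$ be the sum, over all $n_i\geq0$, of the cohomology of the stalks of $I$ at $(E,\sum n_ix_i)$. The morphism $L_n$ gives operators $L_{n,i}$ on $\mathbb W$, lowering $n_i$ by $n$.

The map $\Delta_*\omega_S\to\omega_{S^2}$ is zero on stalks, for degree reasons. Hence the $L_{n,i}$ commute. By Proposition \ref{cofree} and \eqref{product}, $\mathbb W$ is the graded dual of a free module of rank one over $\Q[L_{n,i}]$. The stalks of $K^\bullet$ at our points together form the Koszul complex
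$$\Big(\mathbb W\otimes\Lambda^\bullet(\xi_{n,i}),\ \sum_{n,i} L_{n,i}\,\xi_{n,i}\Big).$$
Its cohomology is one-dimensional and comes from the point where all $n_i=0$. This is the required exactness on stalks.

Put $A_0=j_!\Q[d_k]$. We construct triangles
\begin{equation}\label{tower}
A_p\to K^p\to A_{p+1},\qquad A_p\in D^{\leq0},
\end{equation}
such that each composition $K^{p}\to A_{p+1}\to K^{p+1}$ is $\delta$.

Suppose $A_p\to K^p$ is given, and let $A_{p+1}$ be its cone. To continue, we need the composition $A_p\to K^p\to K^{p+1}$ to vanish. For $p=0$ this holds because $j^*K^1=0$. For $p>0$ the composition vanishes on $K^{p-1}$, since $\delta^2=0$. So it factors through $A_{p-1}[1]$. But $\Hom(A_{p-1}[1],K^{p+1})=0$, because $A_{p-1}\in D^{\leq0}$ and $K^{p+1}\in D^{\geq0}$.

By induction, the cohomology of each stalk of $A_p$ maps isomorphically onto the kernel of $\delta$ in that of $K^p$. Thus $A_p=0$ for large $p$. Descending induction in \eqref{tower} gives $A_p\in D^{\geq0}$ for all $p$. So the triangles \eqref{tower} are short exact sequences in $\mathcal A_k$.
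\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{weights}
On cohomology with compact support, $L_n$ gives a map $V_k\to V_{k-n}\otimes H_*(S)$. Pairing with $\alpha$ defines $L_n(\alpha)$. By Theorem \ref{relations} this is an action of $\fl_S$. By the K\"unneth formula, $H_c^*(U_k,K^\bullet)$ is the charge $k$ part of its Chevalley complex. The triangles \eqref{tower} now give the spectral sequence.

For (2) we restore Tate twists, setting
$$I_\bn=a_{\bn*}\big(I_{k-|\bn|}(-2|\bn|)\boxtimes\omega_{S^p}\big).$$
Then every $K^p$ is a pure complex of Hodge modules of weight $d_k$. By their definitions, $L_n$ and $\Delta_*$ are morphisms of such complexes.

Our t-structure is also defined, by gluing, on complexes of mixed Hodge modules constructible along the $Y_\mu$. The forgetful functor is t-exact and conservative, hence faithful on the heart. So $\delta^2=0$ holds for Hodge modules, and the construction of \eqref{tower} can be carried out for them.

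Under $(*)$ the space $U_k$ is projective. Thus $E_1^{p,q}=H^q(U_k,K^p)$ is pure of weight $d_k+q$. The differentials on the second and later pages change $q$, so they vanish. The formula for the weight filtration follows as well. \qed

\section{Hecke operators on a K3 surface}

\subsection{}
In this section $S$ is a K3 surface, and we prove Theorems \ref{relations} and \ref{K3}. Put $e=d_k/2$. The space $M_k$ is non-empty exactly when $e\geq0$, and it is then connected \cite{Y2}. It carries a universal sheaf $\cE$, since $D\cdot H$ is odd. Let $\mathcal J$ be the universal ideal sheaf on $S^{[e]}\times S$. Put
$$w_k=\ch(\cE)\exp\big(-\tfrac12c_1(\cE)\big)(1+\pt),\qquad w'_e=\ch(\mathcal J)(1+\pt),$$
where $\pt\in H^4(S)$ is the class of a point. The K\"unneth components of $w'_e$ generate the ring $H^*(S^{[e]})$, cf.\ \cite{LQW}.

Let $\tau$ act on $H^0(S)$, $H^2(S)$, $H^4(S)$ by $\frac12$, $1$, $2$, respectively. It is an isometry of the Mukai pairing. The map $\psi=2\tau$ is a ring automorphism of $H^*(S)$.

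\begin{lem}\label{Markman}
There is an isomorphism of graded rings $\Phi:H^*(M_k)\to H^*(S^{[e]})$ such that $(\Phi\otimes\tau)w_k=w'_e$.
\end{lem}

\begin{proof}
We use Markman's theorem \cite{Ma}, in the form given in \cite[Sect.~2.2]{Ob}. It concerns two fine projective moduli spaces of stable sheaves on $S$, of dimension $>2$, and a rational isometry $g$ of the Mukai lattice taking one Mukai vector to the other. It gives a graded ring isomorphism $\Phi$ such that $\Phi\otimes g$ matches the Mukai vectors of the universal sheaves, up to a factor $\exp(l)$ with $l$ in $H^2$ of the moduli space.

For $e\geq2$ we apply this to $g=\tau\circ\exp(-D/2)$, which takes the Mukai vector of $M_k$ to $1+(1-e)\pt$. We get $(\Phi\otimes\tau)w_k=\exp(l)w'_e$ for some $l$. Comparing the components in $H^2\otimes H^0(S)$ shows that $l=0$.

For $e=1$ both moduli spaces are K3 surfaces. After multiplication by the square roots of their Todd classes, $w_k$ and $w'_1$ define isometries $\Psi,\Psi'$ from the Mukai lattice of $S$ to theirs \cite{Mu}. The isometry $\Psi'\tau\Psi^{-1}$ preserves the rank, so it fixes the point class. It is therefore of the form $\exp(l)\Phi$ with $\Phi$ a graded ring isomorphism, and we conclude as before. The case $e=0$ is immediate.
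\end{proof}

\subsection{}
We recall Lehn's results \cite{Le} in the case $K_S=0$. Nakajima's operators $\fq_n(\alpha)$ on $\bigoplus_eH^*(S^{[e]})$ raise $e$ by $n$, and satisfy
$$[\fq_m(\alpha),\fq_n(\beta)]=m\,\delta_{m,-n}\int_S\alpha\beta.$$
Put $\fL_n(\alpha)=\frac12\sum_{i+j=n}(\fq_i\otimes\fq_j)(\Delta_*\alpha)$ for $n\neq0$, and let $\fd$ be multiplication by $c_1(\cO_S^{[e]})$. Then
\begin{equation}\label{Lehn}
[\fd,\fq_n(\alpha)]=n\fL_n(\alpha),\qquad[\fL_m(\alpha),\fq_n(\beta)]=-n\,\fq_{m+n}(\alpha\beta).
\end{equation}

Let $Z$ be the Hecke correspondence of pairs $E\subset E'$ with $E'/E\simeq\C_x$. It has projections $p:Z\to M_k$ and $q:Z\to M_{k-1}\times S$, and $q$ identifies it with the projectivization of the universal sheaf $\cE'$. Put $z=c_1(\cO(1))-\frac12c_1(\cE')$, and define
$$T^a=q_*\circ z^a\circ p^*:H^*(M_k)\to H^*(M_{k-1}\times S).$$
We write $T^a(\alpha)$ for the result of integrating against $\alpha$ over $S$.

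\begin{prop}\label{Hecke}
We have $\Phi\circ T^0(\alpha)=\pm\frac12\,\fq_{-2}(\psi\alpha)\circ\Phi$, with a sign independent of $k$ and $\alpha$.
\end{prop}

\begin{proof}
We use the residue formalism for Hecke operators, as in \cite{Ne1}. For a class $x=r+x_1+x_2+\cdots$, with $x_i$ of degree $2i$, put
$$c(x,z)=z^r\exp\Big(-\sum_{i\geq1}(i-1)!\,x_iz^{-i}\Big).$$
If $x$ is the Chern character of a bundle, this is the monic polynomial whose roots are the Chern roots. Let $\Res_z$ denote the coefficient of $z^{-1}$.

Put $\kappa=\ch(\cO_\Delta)(1+\pt)=\Delta_*(1-\pt)\in H^*(S\times S)$, where the first copy of $S$ records the point $x$. On $Z\times S$ we have $w_k=w_{k-1}-\exp(z)\kappa$. Let $f$ be a polynomial in K\"unneth components along the last copy of $S$. The projective bundle formula, applied to a two-term locally free resolution of $\cE'$, gives
\begin{equation}\label{residue}
T^af(w_k)=\Res_z\frac{z^a\,f\big(w_{k-1}-\exp(z)\kappa\big)}{c\big((1-\pt)w_{k-1},\,z\big)}.
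\end{equation}
The analogous operators $\mathsf T^a$ on Hilbert schemes satisfy the same formula with $w'$ in place of $w$.

Introduce a symbol $t$ with $t^2=-24\,\pt$, so that $2\cosh(t/2)=2-6\,\pt$. The definitions of $\tau$ and $\psi$ give
\begin{gather*}
(\psi\otimes\tau)\kappa=2\Delta_*(1)-8\,\pt\otimes\pt=(2-6\,\pt)\kappa,\\
(\Phi\otimes\psi)\big((1-\pt)w_{k-1}\big)=2(1-4\,\pt)w'_{e-2}=(2-6\,\pt)\ch\mathcal J.
\end{gather*}
Hence the operator $\Theta=(\Phi\otimes\psi)T^0\Phi^{-1}$ is given by
\begin{equation}\label{double}
\Theta f(w'_e)=\Res_z\frac{f\big(w'_{e-2}-2\cosh(t/2)\exp(z)\kappa\big)}{c(\ch\mathcal J,z+t/2)\,c(\ch\mathcal J,z-t/2)}.
\end{equation}

Now compose $\mathsf T^1$ at a point $x_1$ with $\mathsf T^0$ at a point $x_2$. In either order, the result is an iterated residue of
$$z_1\,\zeta(z_1-z_2)\,\frac{f\big(w'_{e-2}-\exp(z_1)\kappa_1-\exp(z_2)\kappa_2\big)}{c(\ch\mathcal J_1,z_1)\,c(\ch\mathcal J_2,z_2)},$$
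where the subscripts refer to the two points, and
$$\zeta(u)=c(\ch\cO_\Delta,u)=1-\Delta_*(u^{-2}+t^2u^{-4}).$$
Since $\zeta$ is even, the two compositions differ only in the order of the residues. So their difference is given by the residue at $z_1=z_2$.

Write $z_1=z+u/2$ and $z_2=z-u/2$. On the diagonal $x_1=x_2$ the fraction above is an even function $G(u^2)$ of $u$, and
$$\Res_u\,(z+u/2)(u^{-2}+t^2u^{-4})\,G(u^2)=\tfrac12G(t^2).$$
Comparing with \eqref{double}, we find $[\mathsf T^1(\alpha),\mathsf T^0(\beta)]=\pm\frac12\Theta(\alpha\beta)$.

On the other hand, $\mathsf T^0=\pm\fq_{-1}$ and $\mathsf T^1=[\mathsf T^0,\fd]$. By \eqref{Lehn}, the same commutator is $\pm\fq_{-2}(\alpha\beta)$. Thus $\Theta(\alpha)=\pm2\fq_{-2}(\alpha)$. It remains to note that $\int_S\circ\,\psi=4\int_S$.
\end{proof}

\subsection{}
Let $\eta\in H^2(M_k)$ correspond to $c_1(\cO_S^{[e]})$ under $\Phi$. It is the degree two part of $-2\int_Sw_k$. So $p^*\eta-q^*\eta=2z$, that is, $2T^1=[T^0,\eta]$.

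The correspondence $Z$ defines morphisms of complexes
$$T^a:P_k\to a_{(1)*}(P_{k-1}\boxtimes\omega_S)[2a-2].$$
Form the iterated commutator of $n$ such morphisms:
$$B_n=[T^1,[T^1,\dots[T^1,T^0]\dots]]:\ P_k\to a_{(1,\dots,1)*}(P_{k-n}\boxtimes\omega_{S^n})[-2].$$
By Proposition \ref{Hecke} and \eqref{Lehn}, on cohomology
\begin{equation}\label{Bn}
\Phi\,B_n(\alpha_1,\dots,\alpha_n)\,\Phi^{-1}=\mathrm{const}\cdot\fq_{-2n}\big(\psi(\alpha_1\cdots\alpha_n)\big),
\end{equation}
with a non-zero constant.

Let $F'\subset\bigoplus_eH^*(S^{[e]})$ be the common kernel of the $\fq_{-2n}(\alpha)$, $n\geq1$. It is the subspace generated from the vacuum by the $\fq_i(\alpha)$ with $i$ odd. By \eqref{Lehn} it is preserved by the $\fL_{-2n}(\alpha)$.

\begin{prop}\label{compare}
We have $\Phi(V_k)=F'_e$. If $e\geq2n$, there is a non-zero constant $r(n,k)$ such that
$$\Phi\,\wL_n(\alpha)\,\Phi^{-1}=r(n,k)\,\fL_{-2n}(\psi\alpha)\quad\text{on }F'_e.$$
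\end{prop}

\begin{proof}
By \eqref{decomp} and Lemma \ref{heart}, the target of $B_n$ lies in $D^{\geq2}$. So $B_n\circ\iota=0$, and \eqref{Bn} gives $\Phi(V_k)\subset F'_e$. By \eqref{decomp},
$$\sum_k\dim H^*(M_k)\,x^e=\Big(\sum_k\dim V_k\,x^e\Big)\prod_{m\geq1}(1-x^{2m})^{-24}.$$
The same relation holds between $H^*(S^{[e]})$ and $F'_e$. Hence the inclusion is an equality.

Let $\overline B_n:P_k\to I_{(1,\dots,1)}[-2]$ be $B_n$ followed by the projection $P_{k-n}\to I_{k-n}$. We claim that
\begin{equation}\label{claim}
\overline B_n\circ\eta\circ\iota=c\cdot\Delta_*\circ\wL_n\quad\text{for some }c\in\Q.
\end{equation}

Hecke morphisms at distinct points $x,y$ commute. Indeed, both compositions are given by the same class on the space of pairs $E\subset E''$ with quotient $\C_x\oplus\C_y$. Near a point of $S^n$ outside the main diagonal, the $n$ entries of $B_n$ therefore fall into two non-empty mutually commuting groups. The iterated commutator vanishes there. Thus $\overline B_n$ vanishes near each point of $\Sigma_n-Y_{(n)}$.

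By Lemma \ref{support}(2), the restriction of $\overline B_n[2]$ to the summand $I_{(m)}$ of $P_k[2]$ factors through a morphism $I_{(m)}\to I_{(n)}$. By Lemma \ref{support}(1), this morphism is a scalar for $m=n$. It is zero for $m\neq n$, since $I_{(m)}$ then has no cohomology in degree $\bp((n))$ along $Y_{(n)}$.

Next consider $\eta\circ\iota:I_k\to P_k[2]$. Its components in the summands with $\ell(\lambda)\geq2$ vanish, because those summands lie in $D^{\geq2}$. Its component in $I_k[2]$ is killed by $\overline B_n$. Its component in $I_{(n)}$ is a multiple of $\wL_n$, because $[\partial]$ spans $H^2(Q_n)$. This proves \eqref{claim}.

By \eqref{Bn} and \eqref{Lehn}, the left side of \eqref{claim} acts on $F'_e$ as a non-zero multiple of
$$\fq_{-2n}(\psi\alpha)\,\fd=2n\,\fL_{-2n}(\psi\alpha),\qquad\alpha=\alpha_1\cdots\alpha_n.$$
It remains to see that this operator is non-zero, for then $c\neq0$ and $\wL_n\neq0$.

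View $F'$ as a polynomial ring in the odd creation operators. Modulo the variables $\fq_i(\pt)$, the operator $\fL_{-2n}(\pt)$ acts on polynomials in the $\fq_i(1)$ as a non-zero homogeneous differential operator with constant coefficients. Such an operator is surjective. So $\fL_{-2n}(\pt)\neq0$ on $F'_e$ for $e\geq2n$.
\end{proof}

The last argument also shows that $\fL_{-2m}(\pt)\fL_{-2n}(\pt)\neq0$ on $F'_e$ for $e\geq2m+2n$.

\subsection{Proof of Theorems \ref{relations} and \ref{K3}}
By Proposition \ref{compare}, $\wL_n\neq0$ on a K3 surface. By Lemma \ref{support}(1), this proves Theorem \ref{relations}(1). So Lemma \ref{universal} applies.

Identify $F'$ with $F$ by $\fq_i=b_{-i}$ and $\fq_{-i}=-b_i$ for odd $i>0$. Then multiply the degree $q$ part of $\Sym^s$ by $(-1)^{\lfloor s/2\rfloor}2^{-q/2}$. This turns $\fL_{-2n}(\psi\alpha)$ into $-2\mathsf L_n(\alpha)$. After changing the constants, we have isomorphisms $V_k\simeq F_e$ under which
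$$\wL_n(\alpha)=r(n,k)\,\mathsf L_n(\alpha).$$
Rescale them so that $r(1,k)=1$ for all $k$.

By Lemma \ref{universal}, $\wL_1(\pt)$ and $\wL_n(\pt)$ commute. Their product is non-zero for $e\geq2n+2$, so $r(n,k)=r(n,k-1)$. Call this number $r_n$. Applying Lemma \ref{universal} once more, we obtain
$$c_{mn}=(m-n)\,r_mr_n/r_{m+n}.$$
Fix one K3 surface with its $H$ and $D$, and use these $r_n$ to define $L_n$ on all surfaces. Since the $c_{mn}$ are universal, Theorem \ref{relations}(2) follows.

For any other choice of K3 surface, $H$ and $D$, the same argument gives $L_n=s_n\mathsf L_n$, with $s_n\neq0$ and $s_1=1$. The relations force $s_ms_n=s_{m+n}$ for $m\neq n$. Hence $s_2=s_3=\cdots$ and $s_2s_3=s_5$, so all $s_n=1$. Together with Theorem \ref{main}, this proves Theorem \ref{K3}. \qed

\section{Cohomology of $N_k$ above the middle dimension}

\subsection{}
We keep the K3 surface, and deduce Theorem \ref{vanishing} from Theorem \ref{K3}. Write $\beta_i=1\cdot t_i$ and $\gamma_i=\pt\cdot t_i$. Let $\fm\subset\fl_S$ be the abelian ideal spanned by the $L_n(\pt)$, and let $\fm'\subset\fm$ be spanned by those with $n$ odd.

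\begin{lem}\label{squarefree}
The cohomology $H^p(\fm',F)$ vanishes for $p>0$. In each level and degree, $H^0(\fm',F)$ has the same dimension as the span of the monomials of $F$ not divisible by any $\beta_i^2$.
\end{lem}

\begin{proof}
Put $\partial_i=i\,\partial/\partial\beta_i$. Then
$$4\,\mathsf L_n(\pt)=\sum_{\substack{i+j=2n\\ i,j>0}}\partial_i\partial_j+2\sum_{j>0}\gamma_j\,\partial_{2n+j},$$
where $i$ and $j$ are odd. Filter the Koszul complex by the degree in the $\gamma_j$. On the associated graded complex only the first sum remains.

Filter again, giving $\beta_i$ the order $i^2$ and $\xi_n$ the order $2n^2$. If $i+j=2n$, then $i^2+j^2\geq2n^2$, with equality only for $i=j=n$. We are left with the Koszul complex of the operators $\partial_n^2$, $n$ odd. These are surjective and act on distinct variables. So its cohomology is their common kernel, placed in $p=0$. Both filtrations are finite in each level, and the lemma follows.
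\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}
Apply the Hochschild--Serre spectral sequences for $\fm'\subset\fm$ and $\fm\subset\fl_S$. They preserve the level and the degree $q$. By Lemma \ref{squarefree}, they compute $H^*(\fl_S,F)$ from a graded space whose basis consists of monomials in the following generators.
$$\begin{array}{l|c|c|c}
\text{generator}&\text{level}&q&p+q\\ \hline
\beta_i,\ i\text{ odd}&i&-2&-2\\
\text{dual of }L_n(\pt),\ n\text{ even}&2n&-4&-3\\
\text{duals of }L_n(H^2(S)),\ 22\text{ for each }n&2n&-2&-1\\
\text{all the others}&>0&\geq0&\geq0
\end{array}$$
Each generator in the first three rows occurs at most once in a monomial.

Consider a monomial of level $e=d/2$. Suppose that it contains $a$ generators from the first row, $b$ from the second, and $c_1,\dots,c_{22}$ from the $22$ series in the third. Since these generators are distinct,
$$e\geq a^2+2b^2+\sum c_i^2.$$
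By the Cauchy--Schwarz inequality,
$$-(p+q)\leq2a+3b+\sum c_i\leq\sqrt{\big(4+\tfrac92+22\big)e}=\tfrac12\sqrt{61d}.$$
So $H_c^i(N_k)=0$ for $i<d-\frac12\sqrt{61d}$. Poincar\'e duality gives (1).

For (2), consider the additive function
$$\text{level}+\big(s+\tfrac14\big)q.$$
It is negative on the first $s$ generators of each of the $24$ series in the first three rows, and positive on every other generator. So the product of these $24s$ generators is the unique monomial on which it is minimal. In particular, no other monomial has the same level and the same $q$, and this one survives in cohomology.

Its level is $s^2+2s(s+1)+22s(s+1)=25s^2+24s$, and it has $p+q=-27s$. Thus $H_c^{d-27s}(N_k)\neq0$ for $d=50s^2+48s$, and (2) follows by duality. \qed

\subsection{}
Finally, we compute the example $d_k=6$ of the Introduction. Put $A=H^*(S)$. Up to rescaling the summands, the level $3$ part of the Chevalley complex is
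$$\Sym^3A\oplus A\longrightarrow A\otimes A,$$
where $x\cdot y\cdot z\mapsto x\otimes yz+y\otimes xz+z\otimes xy$, and the map on the second summand is $\Delta_*$.

The cokernel has dimension $22$ in degree $2$ of $A\otimes A$, dimension $231$ in degree $4$, and is zero otherwise. These give $H_c^3(N_k)$ and $H_c^5(N_k)$. The kernel gives $H_c^i(N_k)$ for $i=6,8,10,12$, of dimensions $2024$, $254$, $22$, $1$. By Poincar\'e duality we obtain the polynomial stated in the Introduction.

\end{document}
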